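\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}[lemma]
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\E}{\mathbb{E}}

\title{Arc-disjoint cycles in regular bipartite tournaments\\ and in regular digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a $k$-regular digraph of any order. We prove that the arcs of $D$ can be partitioned into at least $(1/2-o(1))k^2$ cycles, and into at least $(1-o(1))k^2$ cycles if $D$ is bipartite. Both constants are optimal. The first statement is the asymptotic form of a conjecture of Alon, McDiarmid and Molloy (1996). The second shows that almost all arcs of a regular bipartite tournament can be partitioned into $4$-cycles. We prove this for all Eulerian bipartite tournaments, which gives the asymptotic form of a conjecture of Brualdi and Shen (2002). We also obtain the asymptotic form of Brualdi's conjecture (1980) that interchange graphs of $m\times n$ matrices have diameter at most $mn/4$. The fractional versions of these statements hold with no error term. In particular, an Eulerian bipartite digraph with parts of sizes $m$ and $n$ and with $t\ge1$ arcs has a cycle of length at most $4mn/t$, and this is sharp.
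\end{abstract}

\section{Introduction}

All cycles in this paper are directed. A \emph{digraph} has no loops and no parallel arcs, but it may have cycles of length $2$. It is \emph{Eulerian} if each vertex has equal in-degree and out-degree, and \emph{$k$-regular} if all these degrees are $k$. We do not require connectivity. We write $\nu(D)$ for the largest number of arc-disjoint cycles in $D$. When $D$ is Eulerian, a largest family of arc-disjoint cycles uses every arc.

Partitions of the \emph{vertices} of tournaments into cycles have been studied at length. Extending a theorem of Reid~\cite{R85}, Song~\cite{S93} showed that, with one exception, a $2$-connected tournament on at least six vertices has two complementary cycles of any prescribed lengths. Bessy and Thiebaut~\cite{BT} proved the bipartite analogue: a $k$-regular bipartite tournament which is not the blow-up of a $4$-cycle has complementary cycles of lengths $2p$ and $4k-2p$ whenever $2\le p\le k$. Chang, Wang, Wei and Yan~\cite{CWWY} recently treated regular multipartite tournaments with at least four large parts.

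For partitions of the \emph{arcs} there are two extreme problems. One asks for as few cycles as possible, that is, for Hamilton decompositions. These exist in large regular tournaments by K\"uhn and Osthus~\cite{KO13}, and in large regular bipartite tournaments by Granet~\cite{G22}. The other asks for as many cycles as possible, and it is the subject of this paper. Three conjectures predict the answer.

\begin{conjecture}[Brualdi and Shen~\cite{BS02}]\label{conj:BS}
The arcs of every Eulerian orientation of $K_{m,n}$ can be partitioned into $mn/4$ cycles of length $4$.
\end{conjecture}

Yuster~\cite{Y05} found $(1-o(1))mn/(4+\sqrt8)$ arc-disjoint $4$-cycles in such an orientation. He deduced that a regular tournament on $n$ vertices has $(1-o(1))n^2/(8+\sqrt{32})$ of them.

Conjecture~\ref{conj:BS} is a special case of an older problem. An \emph{interchange} in a $(0,1)$-matrix replaces a submatrix $\left(\begin{smallmatrix}1&0\\0&1\end{smallmatrix}\right)$ by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, or conversely.

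\begin{conjecture}[Brualdi~\cite{B80}]\label{conj:B}
If two $m\times n$ $(0,1)$-matrices have the same row sums and the same column sums, then at most $mn/4$ interchanges transform one into the other.
\end{conjecture}

Brualdi and Shen~\cite{BS02} proved the bound $(3+\sqrt{17})mn/16$, and Shen and Yuster~\cite{SY02} lowered it to $5mn/12$. The third conjecture concerns all regular digraphs, however sparse.

\begin{conjecture}[Alon, McDiarmid and Molloy~\cite{AMM96}]\label{conj:AMM}
Every $k$-regular digraph has $\binom{k+1}{2}$ arc-disjoint cycles.
\end{conjecture}

Its authors obtained $\varepsilon k^2$ cycles for a small $\varepsilon>0$, and Alon~\cite{A96} improved the constant to $1/128$. Buci\'c~\cite{Bu18} showed that minimum out-degree $18\ell$ forces $\ell$ vertex-disjoint cycles. Repeated use of his theorem gives the constant $1/36$.

We determine the correct constant in all three problems. Our main result is the following.

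\begin{theorem}\label{thm:main}
There is an absolute constant $c$ such that every Eulerian digraph $D$ with average out-degree $d$ satisfies
\[\nu(D)\ge d^2/2-c\,d^{49/25}.\]
If $D$ is bipartite, then $\nu(D)\ge d^2-c\,d^{49/25}$.
\end{theorem}

The error term does not depend on the order of $D$. The complete digraph on $k+1$ vertices has $k(k+1)$ arcs, so the constant $1/2$ is optimal. A $k$-regular bipartite tournament has $4k^2$ arcs and no cycle shorter than $4$, so the constant $1$ is optimal too. In dense digraphs we get smaller error terms and can handle unequal parts.

\begin{theorem}\label{thm:dense}
Let $m\le n$ be positive integers.
\begin{itemize}
\item[(i)] Every Eulerian orientation of $K_{m,n}$ has at least $mn/4-6mn^{3/4}$ arc-disjoint $4$-cycles.
\item[(ii)] Every regular tournament on $n$ vertices has $n^2/8-O(n^{7/4})$ arc-disjoint $4$-cycles.
\item[(iii)] If two $m\times n$ $(0,1)$-matrices have the same row sums and the same column sums, then at most $mn/4+2mn^{3/4}$ interchanges transform one into the other.
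\end{itemize}
\end{theorem}

The cycles in (i) and (ii) cover almost all the arcs. The constant in (iii) is also optimal: if exactly half of each row and each column consists of ones, then reaching the complementary matrix takes at least $mn/4$ interchanges.

We do not remove the error terms, so we do not prove the exact forms of the three conjectures. We do prove their fractional versions exactly. Let $jD$ denote $D$ with each arc replaced by $j$ parallel copies.

\begin{theorem}\label{thm:frac}
Let $D$ be an Eulerian digraph with $t\ge1$ arcs.
\begin{itemize}
\item[(i)] If $D$ has $n$ vertices, then $\nu(nD)\ge\sum_{v}\binom{d^+(v)+1}{2}$.
\item[(ii)] If $D$ is bipartite with parts of sizes $m$ and $n$, then $\nu(mD)\ge t^2/(4n)$. Consequently $D$ has a cycle of length at most $4mn/t$.
\end{itemize}
\end{theorem}

Part (i) implies the theorem of Huang, Ma, Shapira, Sudakov and Yuster~\cite{HMSSY} that every feedback arc set of $D$ has at least $t^2/(2n^2)+t/(2n)$ arcs. By part (ii), more than $2mn/(\ell+1)$ arcs force a cycle of length at most $2\ell$. Blow-ups of the cycle of length $2\ell+2$ show that this is sharp. The case $\ell=2$ is the main result of~\cite{SY02}. For $m=n$ we obtain, for Eulerian digraphs and every $\ell$, the bipartite Caccetta--H\"aggkvist statement studied by Seymour and Spirkl~\cite{SS20}. They assume only that all out-degrees exceed $n/(\ell+1)$, and they prove it for $\ell\in\{1,2,3,4,6\}$ and for all large $\ell$.

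\medskip
The proofs start from a simple identity. It writes a matrix with zero column sums as a combination of matrices with only two nonzero rows, and each of these describes a union of $4$-cycles. This gives Theorem~\ref{thm:frac}. A random rounding of the identity gives the next lemma, on which Theorems~\ref{thm:main} and~\ref{thm:dense} both rest.

A \emph{multidigraph} $H$ may have parallel arcs but has no loops. Let $\mu(u,v)$ be its number of arcs from $u$ to $v$. Let $a_0(H)$ be the number of ordered pairs with $\mu(u,v)>0$, and put $Q(H)=\sum_{u,v}\mu(u,v)^2$. In a digraph, both $a_0$ and $Q$ equal the number of arcs.

\begin{lemma}\label{lem:key}
Let $H$ be an Eulerian multidigraph with at least one arc, and write $a_0=a_0(H)$ and $Q=Q(H)$.
\begin{itemize}
\item[(i)] If $H$ has $n$ vertices, then it has at least $a_0^2/(2n^2)-3n^{3/4}\sqrt Q$ arc-disjoint cycles of even length.
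\item[(ii)] If $H$ is bipartite with parts of sizes $m$ and $n$, then
\[\nu(H)\ge a_0^2/(4mn)-2m^{1/2}n^{1/4}\sqrt Q.\]
\end{itemize}
\end{lemma}

To pass from cycles to interchanges we use the following classical formula.

\begin{theorem}[Walkup~\cite{W65}]\label{thm:walkup}
Let $M$ and $M'$ be $(0,1)$-matrices with the same row sums and the same column sums, and suppose that they differ in $t$ entries. Let $D$ be the bipartite digraph on the rows and columns with an arc $xy$ when $M(x,y)>M'(x,y)$ and an arc $yx$ when $M(x,y)<M'(x,y)$. Then the least number of interchanges transforming $M$ into $M'$ is $t/2-\nu(D)$.
\end{theorem}

Section~\ref{sec:def} sets up the notation. Section~\ref{sec:rows} proves Theorem~\ref{thm:frac}, Lemma~\ref{lem:key} and Theorem~\ref{thm:dense}. Section~\ref{sec:main} reduces sparse digraphs to dense ones and proves Theorem~\ref{thm:main}. Section~\ref{sec:cr} discusses what is left open.

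\section{Definitions and Notations}\label{sec:def}

\paragraph*{Generic definitions}
Let $H$ be a multidigraph. Its number of arcs is $a(H)$, so that $a_0(H)\le a(H)\le Q(H)$. The degrees $d^+(v)$ and $d^-(v)$ count arcs with multiplicity, whereas $N^+(v)$ and $N^-(v)$ are the sets of out-neighbors and in-neighbors of $v$. The \emph{imbalance} of $H$ is
\[I(H)=\sum_v|d^+(v)-d^-(v)|.\]

To \emph{split off} two arcs $uv$ and $vw$ at $v$ is to delete them and, if $u\ne w$, to add an arc $uw$. This keeps an Eulerian multidigraph Eulerian and increases no degree. It does not increase $\nu$ either, since a cycle through the added arc gives a closed trail of the original multidigraph, and a closed trail contains a cycle.

Let $D$ be an Eulerian digraph and $S\subseteq V(D)$. Let $e(S)$ be the number of arcs of $D[S]$, and let $b(S)$ be the number of arcs leaving $S$. Split off pairs of arcs at vertices outside $S$ until these vertices are isolated, and then delete them. We write $D\langle S\rangle$ for any multidigraph obtained in this way. It is Eulerian, it consists of $D[S]$ and at most $b(S)$ further arcs, and $\nu(D\langle S\rangle)\le\nu(D)$.

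If $H$ contains two opposite arcs $uv$ and $vu$, then
\begin{equation}\label{eq:digon}
\nu(H-uv-vu)=\nu(H)-1.
\end{equation}
The inequality $\le$ is clear. For the converse, take $\nu(H)$ arc-disjoint cycles. If at most one of them uses a deleted arc, discard that one. If two different cycles use $uv$ and $vu$, their remaining arcs form a nonempty closed trail. This trail contains a cycle, so again only one cycle is lost.

Logarithms are in base $2$, and all constants implied by $O(\cdot)$ are absolute.

\paragraph*{Bipartite multidigraphs and signed matrices}
For a vector or a matrix, $\|\cdot\|$ is the sum of the absolute values of the entries and $\sigma(\cdot)$ is the sum of the entries. Let $B$ be a bipartite multidigraph with bipartition $(X,Y)$, and fix a linear order on $X$. The \emph{matrix of $B$} is the $X\times Y$ matrix given by
\[Z(x,y)=\mu(x,y)-\mu(y,x).\]
Its rows are denoted by $Z_x$. The row and column sums of $Z$ all vanish exactly when $B$ is Eulerian. Define
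\[\psi(Z)=a(B)/2-\nu(B).\]
By~\eqref{eq:digon}, deleting two opposite arcs does not change the right-hand side, so it depends only on $Z$. Every integer matrix $Z$ is the matrix of a bipartite multidigraph with $\|Z\|$ arcs. Also, the arc-disjoint union of multidigraphs with matrices $Z$ and $Z'$ has matrix $Z+Z'$. Hence all integer matrices satisfy
\begin{equation}\label{eq:subadd}
\psi(Z)\le\|Z\|/2\qquad\text{and}\qquad\psi(Z+Z')\le\psi(Z)+\psi(Z').
\end{equation}
The function $\psi$ is the quantity in Walkup's formula, extended to all integer matrices.

For $x<x'$ in $X$ and $f\in\mathbb Z^Y$, let $T_{xx'}(f)$ be the matrix whose row $x$ is $f$, whose row $x'$ is $-f$, and whose other rows are zero. Let $P$ be the sum of the positive entries of $f$, and let $P'=\|f\|-P$. Then $T_{xx'}(f)$ is the matrix of a union of $P$ paths of length $2$ from $x$ to $x'$ and $P'$ such paths from $x'$ to $x$. These paths form $\min(P,P')$ arc-disjoint $4$-cycles, and therefore
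\begin{equation}\label{eq:tworows}
\psi(T_{xx'}(f))\le\max(P,P')=\frac{\|f\|+|\sigma(f)|}{2}.
\end{equation}

Finally, put
\[\Phi(Z)=\frac1{2|X|}\sum_{x<x'}\|Z_x-Z_{x'}\|,\qquad
W(B)=\frac1{2|X|}\sum_{y\in Y}\big(|N^-(y)|^2+|N^+(y)|^2\big).\]
Here and below, $0/0$ is read as $0$.

\section{From pairs of rows to arc-disjoint cycles}\label{sec:rows}

We will show that $\psi(Z)$ is not much larger than $\Phi(Z)$. The first lemma converts such a bound into a number of cycles.

\begin{lemma}\label{lem:count}
If $B$ is a bipartite multidigraph with matrix $Z$, then
\[a(B)/2-\Phi(Z)\ge W(B).\]
\end{lemma}

\begin{proof}
Let $s=|X|$; we may assume that $s\ge1$. For real numbers $z$ and $z'$, the quantity $|z|+|z'|-|z-z'|$ equals $2\min(|z|,|z'|)$ if $zz'>0$, and equals $0$ otherwise. Summing over the pairs of entries of each column gives
\begin{equation}\label{eq:count}
\frac{\|Z\|}2-\Phi(Z)=\frac1{2s}\sum_{y\in Y}\Big(\sum_x|Z(x,y)|+2\sum{}^{*}\min\big(|Z(x,y)|,|Z(x',y)|\big)\Big),
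\end{equation}
where $\sum^*$ runs over the pairs $x<x'$ with $Z(x,y)Z(x',y)>0$. If column $y$ has $\alpha$ positive and $\beta$ negative entries, its bracket is at least $\alpha+\beta+2\binom\alpha2+2\binom\beta2=\alpha^2+\beta^2$.

Write $p=|N^-(y)|$, $q=|N^+(y)|$ and $\delta=|N^-(y)\cap N^+(y)|$. Then $\alpha\ge p-\delta$ and $\beta\ge q-\delta$, and the arcs at $y$ contribute at least $\delta$ to $(a(B)-\|Z\|)/2$. So the contribution of $y$ to $a(B)/2-\Phi(Z)$ is at least
\[\delta+\frac{(p-\delta)^2+(q-\delta)^2}{2s}=\frac{p^2+q^2}{2s}+\frac{\delta\,\big(s-(p+q-\delta)\big)}{s}.\]
The last term is nonnegative, because $y$ has $p+q-\delta$ neighbors in $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
Let $B$ be an Eulerian bipartite multidigraph with matrix $Z$, and let $s=|X|$. The columns of $Z$ sum to zero, so $\sum_{x'}(Z_x-Z_{x'})=sZ_x$ for every $x$. In other words,
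\begin{equation}\label{eq:identity}
sZ=\sum_{x<x'}T_{xx'}(Z_x-Z_{x'}).
\end{equation}
The rows of $Z$ also sum to zero, so~\eqref{eq:subadd} and~\eqref{eq:tworows} give $\psi(sZ)\le s\Phi(Z)$. Since $sZ$ is the matrix of $sB$, this means that
\begin{equation}\label{eq:frac}
\nu(sB)\ge s\big(a(B)/2-\Phi(Z)\big).
\end{equation}

For (ii), take $B=D$ with $|X|=m$ and $|Y|=n$. We have $\sum_{y\in Y}d^+(y)=t/2$, so Lemma~\ref{lem:count} yields
\[\nu(mD)\ge\sum_{y\in Y}d^+(y)^2\ge t^2/(4n).\]
As $mD$ has $mt$ arcs, one of these cycles has length at most $4mn/t$.

For (i), let $X=\{x_v: v\in V(D)\}$ and $Y=\{y_v:v\in V(D)\}$. Give $B$ an arc $x_uy_v$ for each arc $uv$ of $D$, and $d^+(v)$ parallel arcs $y_vx_v$ for each vertex $v$. Then $B$ is Eulerian and $a(B)=\|Z\|$. The nonzero entries of column $y_v$ are $d^+(v)$ ones and one entry $-d^+(v)$. Its bracket in~\eqref{eq:count} is therefore $d^+(v)^2+d^+(v)$, and~\eqref{eq:frac} gives $\nu(nB)\ge\sum_v\binom{d^+(v)+1}2$. Identifying each $x_v$ with $y_v$ turns arc-disjoint cycles of $nB$ into arc-disjoint cycles of $nD$.
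\end{proof}

To find cycles in $B$ itself, we divide~\eqref{eq:identity} by $s$ and round. The loss is small when $X$ is small. We will need this for multidigraphs that are only close to Eulerian.

\begin{lemma}\label{lem:thin}
Every bipartite multidigraph $B$ with bipartition $(X,Y)$ satisfies
\[\nu(B)\ge W(B)-\tfrac12I(B)-\tfrac12|X|\sqrt{a(B)}.\]
\end{lemma}

\begin{proof}
Let $Z$ be the matrix of $B$ and let $s=|X|$; we may assume that $s\ge1$. For $x<x'$ put $f_{xx'}=(Z_x-Z_{x'})/s$. Let $g$ be the $X\times Y$ matrix each of whose rows is $\frac1s\sum_xZ_x$. Fix $y\in Y$. For every $x\in X$ we have
\begin{equation}\label{eq:flow}
\sum_{x'>x}f_{xx'}(y)-\sum_{x'<x}f_{x'x}(y)+g(x,y)=Z(x,y).
\end{equation}
View~\eqref{eq:flow} as a system of $s$ linear equations in the numbers $f_{xx'}(y)$ and $g(x,y)$. Each unknown has at most one coefficient $1$, at most one coefficient $-1$, and no other nonzero coefficient. So the system is totally unimodular, and its right-hand side is integral. Restrict each unknown to lie between the floor and the ceiling of its present value. By the Hoffman--Kruskal theorem (see~\cite{Sch86}), the resulting polytope has integral vertices. Our solution is thus the expectation of a random integral solution in this polytope.

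Make these random choices independently for the different $y\in Y$. We obtain integer vectors $F_{xx'}$ and an integer matrix $G$ with
\[Z=G+\sum_{x<x'}T_{xx'}(F_{xx'}).\]
By~\eqref{eq:subadd} and~\eqref{eq:tworows},
\begin{equation}\label{eq:round}
2\psi(Z)\le\E\|G\|+\sum_{x<x'}\E\|F_{xx'}\|+\sum_{x<x'}\E|\sigma(F_{xx'})|.
\end{equation}
No rounded entry takes both positive and negative values. Hence
\[\E\|G\|=\|g\|=\sum_{y\in Y}|d^+(y)-d^-(y)|,\qquad\sum_{x<x'}\E\|F_{xx'}\|=\sum_{x<x'}\|f_{xx'}\|=2\Phi(Z).\]

It remains to bound the last sum in~\eqref{eq:round}. A random variable with mean $z$ and values in $\{\lfloor z\rfloor,\lceil z\rceil\}$ has variance at most $|z|$. By independence, $\sigma(F_{xx'})$ has variance at most $\|f_{xx'}\|$, and so
\[\E|\sigma(F_{xx'})|\le|\sigma(f_{xx'})|+\sqrt{\|f_{xx'}\|}.\]
The triangle inequality gives
\[\sum_{x<x'}|\sigma(f_{xx'})|\le\sum_{x\in X}|d^+(x)-d^-(x)|,\qquad\sum_{x<x'}\|f_{xx'}\|\le\|Z\|\le a(B).\]
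By the second bound and the Cauchy--Schwarz inequality, $\sum_{x<x'}\sqrt{\|f_{xx'}\|}\le s\sqrt{a(B)}$. Thus~\eqref{eq:round} gives
\[\psi(Z)\le\Phi(Z)+\tfrac12I(B)+\tfrac12s\sqrt{a(B)}.\]
Since $\nu(B)=a(B)/2-\psi(Z)$, Lemma~\ref{lem:count} finishes the proof.
\end{proof}

We now cut a multidigraph at random into bipartite pieces, each with one small side.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
In case (i) let $U=V(H)$. In case (ii) let $U$ be the part of size $m$, and let $Y$ be the other part. Let $h$ be a positive integer, to be fixed below. Give the vertices of $U$ independent uniform colors from $\{1,\dots,h\}$, and let $X_i$ be the set of vertices of color $i$. Put $Y_i=\bigcup_{j>i}X_j$ in case (i), and $Y_i=Y$ in case (ii).

Let $B_i$ consist of all arcs of $H$ between $X_i$ and $Y_i$, with bipartition $(X_i,Y_i)$. The $B_i$ are arc-disjoint and their cycles have even length. By Lemma~\ref{lem:thin}, it suffices to bound from below the expectation of
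\begin{equation}\label{eq:three}
\sum_iW(B_i)-\frac12\sum_iI(B_i)-\frac12\sum_i|X_i|\sqrt{a(B_i)}.
\end{equation}
For a vertex $v$, put
\[\xi(v,j)=\sum_{u\in X_j}\big(\mu(v,u)-\mu(u,v)\big),\qquad Q_v=\sum_u\big(\mu(v,u)^2+\mu(u,v)^2\big).\]

\medskip\noindent\textbf{Claim.} \emph{The following estimates hold.}
\begin{itemize}\itshape
\item[(a)] For $N\subseteq U$ we have $\E\big(|N\cap X_i|^2/|X_i|\big)\ge|N|^2/(h|U|)$. This remains true if we condition on one vertex outside $N$ having a given color other than $i$.
\item[(b)] If all neighbors of $v$ lie in $U$, then $\E\sum_j|\xi(v,j)|\le\sqrt{hQ_v}$.
\item[(c)] We have $\E\sum_i|X_i|\sqrt{a(B_i)}\le\sqrt{(|U|+|U|^2/h)\,Q}$.
\end{itemize}

\noindent\emph{Proof of the claim.} By the Cauchy--Schwarz inequality, the expectation in (a) is at least $(\E|N\cap X_i|)^2/\E|X_i|$. With or without the conditioning, $\E|N\cap X_i|=|N|/h$ and $\E|X_i|\le|U|/h$.

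In (b), the variable $\xi(v,j)$ is a sum of independent terms. Its mean is zero because $H$ is Eulerian, and its variance is at most $Q_v/h$. So $\E|\xi(v,j)|\le\sqrt{Q_v/h}$.

The sum in (c) is at most $(\sum_i|X_i|^2)^{1/2}\sqrt Q$, and $\E\sum_i|X_i|^2\le|U|+|U|^2/h$. Concavity of the square root gives (c).\hfill$\diamond$

\medskip\noindent\textbf{Case (i).} Take $h=\lceil\sqrt n\rceil\le2\sqrt n$. A vertex of color $j$ lies in $Y_i$ for the $j-1$ indices $i<j$, and the mean of $j-1$ is $(h-1)/2$. By (a),
\[\E\sum_iW(B_i)\ge\frac{h-1}2\sum_v\frac{|N^-(v)|^2+|N^+(v)|^2}{2hn}\ge\Big(1-\frac1h\Big)\frac{a_0^2}{2n^2}.\]
Since $a_0\le n^2$ and $a_0\le Q$, we have $a_0^2/(2hn^2)\le\frac12n^{3/4}\sqrt Q$.

Let $v$ have color $j$. It contributes $|\xi(v,i)|$ to $I(B_i)$ for each $i<j$, and at most $\sum_{i>j}|\xi(v,i)|$ to $I(B_j)$. As $\sum_vQ_v=2Q$, estimate (b) gives
\[\E\sum_iI(B_i)\le\sqrt{2hnQ}\le2n^{3/4}\sqrt Q.\]
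The bound in (c) is at most $\sqrt2\,n^{3/4}\sqrt Q$. Since $\frac12+1+\frac{\sqrt2}2<3$, the expectation of~\eqref{eq:three} is at least $a_0^2/(2n^2)-3n^{3/4}\sqrt Q$.

\medskip\noindent\textbf{Case (ii).} Take $h=\lceil m/\sqrt n\rceil$. We have $\sum_{y\in Y}(|N^-(y)|+|N^+(y)|)=a_0$, so (a) gives
\[\E\sum_iW(B_i)\ge\sum_{y\in Y}\frac{|N^-(y)|^2+|N^+(y)|^2}{2m}\ge\frac{a_0^2}{4mn}.\]
Put $K=(2m\sqrt n\,Q)^{1/2}$. If $h=1$, then $I(B_1)=0$. Otherwise $h\le2m/\sqrt n$. The vertices of $X_i$ contribute nothing to $I(B_i)$, and $\sum_{y\in Y}Q_y=Q$. So (b) gives $\E\sum_iI(B_i)\le\sqrt{hnQ}\le K$. The bound in (c) is also at most $K$. Thus the expectation of~\eqref{eq:three} is at least $a_0^2/(4mn)-K$, which is enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Consider a digraph with $t$ arcs and no $2$-cycle, and a family of $r$ arc-disjoint even cycles in it. If $r_4$ of them have length $4$, then $4r_4+6(r-r_4)\le t$, that is, $r_4\ge3r-t/2$. In (i) we have $t=mn$, and Lemma~\ref{lem:key}(ii) gives $r\ge mn/4-2mn^{3/4}$. In (ii) we have $t=\binom n2$, and Lemma~\ref{lem:key}(i) gives $r\ge(n-1)^2/8-3n^{7/4}$. Both statements follow.

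For (iii), assume that the two matrices differ, and let $D$ and $t\le mn$ be as in Theorem~\ref{thm:walkup}. The digraph $D$ is Eulerian. By Lemma~\ref{lem:key}(ii), the number of interchanges needed is
\[\frac t2-\nu(D)\le\frac t2-\frac{t^2}{4mn}+2mn^{3/4}=\frac{mn}4-\frac{(mn-t)^2}{4mn}+2mn^{3/4}.\qedhere\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Lemma~\ref{lem:key} is useful only when the order is not much larger than the average degree. We show that an Eulerian digraph $D$ with few arc-disjoint cycles has a small set $S$ that induces nearly the full average degree and sends out few arcs. The multidigraph $D\langle S\rangle$ may have many parallel arcs, so we spread these out before applying the lemma. Gir\~ao and Letzter~\cite{GL24} also pass from a sparse Eulerian digraph to a dense one by splitting off, in their work on immersions. Here we must do so while losing only an $o(1)$ fraction of the degree.

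\subsection{Cutting into small parts}

The next lemma uses the ball-growing argument of Leighton and Rao~\cite{LR99} and Seymour~\cite{Se95}.

\begin{lemma}\label{lem:half}
Let $H$ be an Eulerian multidigraph with $n\ge2$ vertices and $t$ arcs, and let $\nu_0\ge\max(\nu(H),1)$. Then $V(H)$ has a partition into sets of size at most $\lceil n/2\rceil$ with at most $12\sqrt{\nu_0t\log(2n)}$ arcs between different sets.
\end{lemma}

\begin{proof}
Let $L=\log(2n)$. If $t\le\nu_0L$, the partition into single vertices will do. Otherwise put $\varphi=\sqrt{\nu_0L/t}<1$ and $r=\lceil L/\varphi\rceil\le2L/\varphi$. Delete the arcs of a maximal family of arc-disjoint cycles of length at most $2r$. This removes at most $2r\nu_0$ arcs. The remaining multidigraph $H'$ is Eulerian and has no cycle of length at most $2r$. Give each vertex the weight $w(v)=d_H^+(v)+t/n$, so that the total weight is $2t$.

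\begin{claim}\label{cl:ball}
Every nonempty $U\subseteq V(H)$ has a nonempty subset $R$ with $|R|\le\lceil n/2\rceil$ such that $H'$ has at most $\varphi w(R)$ arcs from $R$ to $U\setminus R$, or at most $\varphi w(R)$ arcs from $U\setminus R$ to $R$.
\end{claim}

\begin{proof}
Fix $v\in U$. In $H'[U]$, consider the set of vertices reached from $v$ in at most $r$ steps, and the set of vertices that reach $v$ in at most $r$ steps. These sets share only $v$, so one of them has size at most $\lceil n/2\rceil$. By symmetry, suppose that it is the first. Let $R_i$ be the set of vertices reached from $v$ in at most $i$ steps.

Every arc of $H'$ from $R_i$ to $U\setminus R_i$ ends in $R_{i+1}\setminus R_i$, and the weight of a vertex is at least its in-degree. So if none of $R_0,\dots,R_{r-1}$ is suitable, then $w(R_{i+1})>(1+\varphi)w(R_i)$ for all $i<r$. As $1+\varphi\ge2^\varphi$, this gives $w(R_r)>2^{\varphi r}t/n\ge2t$, which is impossible.
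\end{proof}

Start with $U=V(H)$ and repeatedly remove a set $R$ given by Claim~\ref{cl:ball}. Arrange the removed sets on a line. In the first alternative of the claim, place $R$ to the right of all sets removed later. In the second, place it to their left. Then at most $2\varphi t$ arcs of $H'$ go from a set to a set on its left. Since $H'$ is Eulerian, at most $4\varphi t$ of its arcs, counted in both directions, cross any given gap between consecutive sets.

Let $V_1$ be the union of the longest initial sequence of sets with at most $n/2$ vertices in total. Let $V_2$ be the next set, and let $V_3$ be the union of the others. Each $V_i$ has size at most $\lceil n/2\rceil$. The number of arcs of $H$ between them is at most $2r\nu_0+8\varphi t\le12\sqrt{\nu_0tL}$.
\end{proof}

\begin{lemma}\label{lem:parts}
Let $D$ be an Eulerian digraph with $n$ vertices and $t$ arcs, let $\nu_0\ge\max(\nu(D),1)$, and let $N\ge2$ be an integer. Then $V(D)$ has a partition into sets of size at most $N$ with $O\big(\sqrt{\nu_0tn\log N/N}\big)$ arcs between different sets.
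\end{lemma}

\begin{proof}
Start with the single part $V(D)$. While some part $S$ has more than $N$ vertices, divide it by applying Lemma~\ref{lem:half} to $D\langle S\rangle$. This multidigraph contains $D[S]$ and has at most $t_S=\sum_{v\in S}d_D^+(v)$ arcs. So the step cuts at most $12\sqrt{\nu_0t_S\log(2|S|)}$ arcs of $D$.

Fix $j\ge0$, and consider the sets $S$ divided during the process that satisfy $2^jN<|S|\le2^{j+1}N$. The pieces of such a set have size at most $2^jN$, so these sets are pairwise disjoint. Hence there are at most $n/(2^jN)$ of them, and their values $t_S$ sum to at most $t$. By the Cauchy--Schwarz inequality, dividing them cuts at most
\[12\sqrt{\frac{\nu_0tn\,(j+2+\log N)}{2^jN}}\]
arcs. Summing over $j$ proves the lemma.
\end{proof}

\subsection{Spreading the parallel arcs}

\begin{lemma}\label{lem:spread}
Let $H$ be an Eulerian multidigraph on $s$ vertices, formed by a spanning digraph $G$ with $e$ arcs together with at most $b$ further arcs. Let $\theta>0$. Then there is an Eulerian multidigraph $H'$ on the same vertices with
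\[\nu(H')\le\nu(H),\qquad a_0(H')\ge e-3b-3\theta s,\qquad Q(H')\le4s^2(1+s/\theta).\]
If $G$ is bipartite, then $H'$ can be chosen bipartite.
\end{lemma}

\begin{proof}
Call the arcs of $G$ \emph{old} and the other arcs \emph{new}. Any arc created by splitting off is new. If $G$ is bipartite, let $Y$ be one of its two parts. Otherwise let $Y=\emptyset$. As long as possible, apply the first of the following rules that is available.
\begin{itemize}
\item[(R1)] If a vertex is entered by a new arc and left by a new arc, split off these two arcs.
\item[(R2)] If a vertex $y\in Y$ is incident with a new arc, split this arc off at $y$ together with an old arc.
\item[(R3)] If a vertex is incident with at least one but fewer than $\theta$ old arcs, declare these arcs new.
\end{itemize}
The old arc needed in (R2) exists, because the multidigraph is Eulerian and (R1) is not available.

Rules (R1) and (R2) decrease the number of arcs, and (R3) is used at most once at each vertex. So the process stops, and (R3) affects at most $\theta s$ arcs in total. To count the uses of (R2), consider the number of ends of new arcs that lie in $Y$. It is at most $2b$ at the start. Rule (R1) does not increase it, and (R3) increases it by at most $\theta s$ in total. Each use of (R2) decreases it, since the other end of the old arc is outside $Y$. So (R2) is used at most $2b+\theta s$ times.

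At the end there are therefore at least $e-2b-2\theta s$ old arcs and at most $b+\theta s$ new arcs. No new arc has an end in $Y$. Let $\mu'(x,y)$ be the number of new arcs from $x$ to $y$, and let $i(x)$ be the number of old arcs entering $x$.

\begin{claim}\label{cl:ends}
If $c\ge1$ new arcs leave $x$, then $i(x)\ge c$ and $i(x)\ge\theta/2$. At most $s$ new arcs enter any vertex.
\end{claim}

\begin{proof}
As (R1) is not available, no new arc enters $x$. So $i(x)$ equals $c$ plus the number of old arcs leaving $x$. Hence $i(x)\ge c$, and at least half of the old arcs at $x$ enter $x$. As (R3) is not available, there are at least $\theta$ old arcs at $x$. Finally, if a new arc enters $y$, then all arcs leaving $y$ are old, and so $d^-(y)=d^+(y)\le s$.
\end{proof}

Independently for each vertex $x$, choose a uniformly random injection from the new arcs leaving $x$ to the old arcs entering $x$. No arc lies in two of the pairs so formed. Split off all these pairs, and call the result $H'$. It is Eulerian and $\nu(H')\le\nu(H)$. It keeps at least $e-3b-3\theta s$ old arcs, no two of which are parallel. This proves the bound on $a_0(H')$.

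Suppose that $G$ is bipartite. Each new arc $wy$ of $H'$ comes from an old arc $wx$ and a new arc $xy$. Here $x,y\notin Y$, and hence $w\in Y$. So $H'$ is bipartite.

It remains to bound $Q(H')$. Let $M(w,y)$ be the number of new arcs of $H'$ from $w$ to $y$. For each $x$ there is at most one old arc $wx$. So $M(w,y)$ is a sum of independent indicator variables, one for each $x$ with $\mu'(x,y)>0$, of mean at most $\mu'(x,y)/i(x)$. By Claim~\ref{cl:ends}, $\E M(w,y)\le2s/\theta$, and therefore
\[\E\big(M(w,y)^2\big)\le(1+2s/\theta)\,\E M(w,y).\]
Each new arc of $H'$ used up one old arc in the last step, so $\sum_{w,y}M(w,y)\le s^2$. Thus some outcome satisfies $\sum_{w,y}M(w,y)^2\le s^2(1+2s/\theta)$. For this outcome,
\[Q(H')\le\sum_{w\ne y}\big(1+M(w,y)\big)^2\le2s^2+2s^2(1+2s/\theta)=4s^2(1+s/\theta).\qedhere\]
\end{proof}

\subsection{End of the proof}

Let $D$ be an Eulerian digraph with $n$ vertices and $dn$ arcs. By increasing the constant $c$ of Theorem~\ref{thm:main}, we may assume that $d$ is large. We may also assume that $\nu(D)\le d^2$, since otherwise there is nothing to prove. Put
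\[N=\lceil d^{13/12}\rceil\qquad\text{and}\qquad\theta=d^{23/24}.\]

Apply Lemma~\ref{lem:parts} with $\nu_0=d^2$. We obtain a partition of $V(D)$ into sets of size at most $N$, with $\Gamma=O(n\theta\sqrt{\log d})$ arcs between different sets. Summing over the sets $S$ of the partition gives
\[\sum_S\big(e(S)-3b(S)\big)=dn-4\Gamma.\]
So one of them, of size $s\le N$, satisfies
\[\frac{e(S)-3b(S)}{s}\ge d-O(\theta\sqrt{\log d}).\]

Apply Lemma~\ref{lem:spread} to $H=D\langle S\rangle$ and $G=D[S]$. It gives an Eulerian multidigraph $H'$ on $s$ vertices, bipartite if $D$ is bipartite, with $\nu(H')\le\nu(D)$ and
\[\frac{a_0(H')}{s}\ge d-O(\theta\sqrt{\log d})>0,\qquad Q(H')\le\frac{8N^3}{\theta}.\]
It follows that
\[\frac{a_0(H')^2}{s^2}\ge d^2-O\big(d^{47/24}\sqrt{\log d}\big)\]
and
\[s^{3/4}\sqrt{Q(H')}=O\big(N^{9/4}\theta^{-1/2}\big)=O\big(d^{47/24}\big).\]
Lemma~\ref{lem:key}(i) now gives $\nu(D)\ge d^2/2-O(d^{47/24}\sqrt{\log d})$.

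If $D$ is bipartite, let $s_1$ and $s_2$ be the sizes of the parts of $H'$. Then $4s_1s_2\le s^2$ and $s_1^{1/2}s_2^{1/4}\le s^{3/4}$. So Lemma~\ref{lem:key}(ii) gives $\nu(D)\ge d^2-O(d^{47/24}\sqrt{\log d})$. Since $47/24<49/25$, Theorem~\ref{thm:main} is proved.\qed

\section{Concluding remarks}\label{sec:cr}

We have not tried to optimize the exponents in the error terms. Nutov and Yuster~\cite{NY07} proved that the fractional and integral cycle packing numbers of a digraph on $n$ vertices differ by $o(n^2)$. Together with Theorem~\ref{thm:frac}, this gives another route to the asymptotic results in digraphs of positive density. The polynomial saving in Lemma~\ref{lem:key} is what our reduction from sparse digraphs needs.

By Theorem~\ref{thm:frac}, only integrality stands between our results and the exact conjectures. The natural integral form of part (ii) is the following. Problems of this kind go back to~\cite{BS02}.

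\begin{conjecture}\label{conj:exact}
Every Eulerian bipartite digraph with $t$ arcs and parts of sizes $m$ and $n$ has at least $t^2/(4mn)$ arc-disjoint cycles.
\end{conjecture}

By the proof of Theorem~\ref{thm:dense}, Conjecture~\ref{conj:exact} implies both Conjecture~\ref{conj:BS} and Conjecture~\ref{conj:B}.

Finally, we used the equality of in-degrees and out-degrees in two places: in deriving~\eqref{eq:frac} and its rounded form, and in splitting off. The weaker bounds that follow from~\cite{A96,Bu18} need only minimum out-degree $k$. We do not know whether this hypothesis alone forces $(1/2-o(1))k^2$ arc-disjoint cycles.

\end{document}
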